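# Planar maps with constrained vertex and face degrees: an ADE criterion for algebraicity, and triangulations of minimum degree five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernardi proved that non-separable triangulations whose vertices away from the root edge have degree at least $d\le5$ have an algebraic generating function. We consider planar hypermaps whose three degree distributions are weighted by arbitrary rational series, of degrees $d_1,d_2,d_3$. We prove that the generating function is algebraic if $1/d_1+1/d_2+1/d_3>1$, and generically not D-finite otherwise. We also solve the problem left open by Bernardi: we count explicitly the non-separable triangulations in which every vertex has degree at least 5, and likewise the simple ones.

## 1. Introduction

### Previous results

The best results we know for maps with constraints on both vertex and face degrees are the following.

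- Bernardi [1], extending Gao and Wormald [14], found algebraic equations for non-separable triangulations of minimum degree at least 3 or 4. For degree 5 he had to exempt the two ends of the root edge. Without this exemption he obtained no equation, and only the order of magnitude of the coefficients.
- Gao, Wanless and Wormald [13] counted the smaller class of 5-connected triangulations, and Fusy [12] recently gave a bijective approach. Brinkmann and McKay [8] generated simple triangulations of minimum degree 5 by computer.
- Bousquet-Mélou and Schaeffer [5] proved algebraicity for hypermaps in which two of the three degree distributions are controlled, with bounded degrees.
- Di Francesco and Itzykson [9] gave a character expansion for maps with arbitrary vertex and face weights. Kazakov, Staudacher and Wynter [15] analysed it by a non-rigorous saddle point method and solved several special cases.

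Bousquet-Mélou [4, Question 7.3] asked under what condition such doubly constrained families are algebraic.

### New results

A *hypermap* with $n$ darts is a transitive triple of permutations of $\{1,\dots,n\}$ with $\sigma_1\sigma_2\sigma_3=1$. It is *planar* if the three permutations have $n+2$ cycles in total. Give each $k$-cycle of $\sigma_i$ the weight $a_{ik}$, and put
$$F=\sum_{n\ge1}\frac{t^n}{n!}\sum_{\text{planar}}(\text{product of the weights}),\qquad M=t\,\partial_tF,\qquad a_i(z)=\sum_{k\ge1}a_{ik}z^k .$$
Then $M$ counts rooted planar hypermaps. We say that $a_i$ has *order at most $d$* if $a_i=P_i/Q_i$ for polynomials of degree at most $d$ with $P_i(0)=0$ and $Q_i(0)=1$.

**Theorem 1.** *Let $d_1,d_2,d_3\ge 1$, and let $a_i=P_i/Q_i$ be the general series of order at most $d_i$, with indeterminate coefficients.*

*(a) If $1/d_1+1/d_2+1/d_3>1$, then $M$ is algebraic in $t$ and these coefficients. So is every specialization of $M$.*

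*(b) Otherwise $M$ is not D-finite in $t$, and hence not algebraic.*

Ordinary rooted maps, with loops and multiple edges allowed, are the case $a_1=z^2$. The order of a set $D$ of allowed degrees is that of $\sum_{k\in D}z^k$. Subsets of $\{1,\dots,d\}$, the set $\{k\ge d\}$, and unions of residue classes modulo $d$ all have order at most $d$.

**Corollary 2.** *Rooted planar maps have an algebraic generating function whenever the orders of the face and vertex weights are, in either order, at most $(3,5)$, or at most $(2,d)$ for some $d$. For triangulations the bound 5 cannot be raised to 6.*

This covers, for example:

- triangulations counted by size and by the numbers of vertices of degrees 1, 2, 3 and 4;
- triangulations whose degrees are all odd and at least 5, or lie in given residue classes modulo 5;
- quadrangulations and pentagulations with all degrees at least 3;
- maps with all vertex degrees at least 5 and all face degrees at least 3.

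The second theorem concerns Bernardi's own class. Put
$$\gamma_2=-t+\frac{3t^2}{1+t}-2t^3+t^4,\qquad \gamma_3=1-t+\frac{3t^2}{1+t}-t^3,\qquad \gamma_4=-t+\frac{2t^2}{1+t},$$
$$c_2=3t\gamma_2',\qquad c_3=2t\gamma_3'+\gamma_3,\qquad c_4=\tfrac32(t\gamma_4'+\gamma_4).$$
For series $r,s$ put
$$\begin{aligned}
Y_2&=r-t\gamma_4r^3-ts^2-1,\\
Y_3&=ts\,(r-3t\gamma_4r^3-2ts^2)-t,\\
Y_4&=t\,(2r^2-3t\gamma_4r^4-2trs^2-6t^2\gamma_4r^3s^2-3t^2s^4)-2t-2t^2 .
\end{aligned}$$

**Theorem 3.** *Let $k_n^*$ be the number of rooted non-separable triangulations with $3n$ edges in which every vertex has degree at least 5. Define $r,s\in\mathbb Q[[t]]$ by*
$$s=r^2(\gamma_3+3t\gamma_4s),\tag{1}$$
$$1/r=1-\gamma_2-2t\gamma_3s-3t\gamma_4(r+ts^2).\tag{2}$$

*(a) We have $\sum_nk_n^*t^n=c_2Y_2+c_3Y_3+c_4Y_4$.*

*(b) The same formula counts the simple triangulations in this class if (2) is replaced by $Y_2=0$.*

*(c) We have $k_n^*\sim\lambda n^{-5/2}\rho^{-n}$ for some $\lambda>0$, where $1/\rho\approx4.06$ is Bernardi's growth constant.*

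Section 2 proves a hypermap version of the saddle point equations of [15], by a different method. In Section 3, sums over orbits of a Weyl group remove the monodromy of these equations. This device comes from Nekrasov and Pestun [17], and a related ADE phenomenon appears in [3]. Section 4 proves the negative statements. Section 5 proves Theorem 3 and is independent of Sections 2–4.

## 2. Equations for arbitrary weights

Write $F_{ik}=\partial F/\partial a_{ik}$. The series $kF_{ik}=O(t^k)$ counts rooted planar hypermaps whose root lies in a $k$-cycle of $\sigma_i$, this cycle being unweighted. Put
$$\alpha_i(z)=\sum_{k\ge1}kF_{ik}z^{-k},\qquad u_i=a_i+\alpha_i .$$
The cycle lengths of $\sigma_i$ add up to $n$, so $M=\frac12[z^0]u_i^2$.

**Lemma 4.** *For every $m\ge0$, the series $[z^0]u_i^m$ does not depend on $i$.*

*Proof.* Let $Z$ be the exponential generating function of all triples with product 1, transitive or not, with weight $t\hbar$ per dart and $a_{ik}/\hbar$ per cycle. By Euler's formula, $\log Z=\hbar^{-2}F+O(\hbar^0)$. By Frobenius' formula,
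$$Z=\sum_\lambda (t\hbar)^{|\lambda|}\frac{|\lambda|!}{\dim\lambda}\prod_{i=1}^3s_\lambda\big|_{p_k=a_{ik}/\hbar},$$
where $s_\lambda$ is a Schur function and the $p_k$ are the power sums.

Every $s_\lambda$ is an eigenvector of the operator
$$Ef=[z^0]\ \exp\Big(\sum_k\frac{1-q^{-k}}k\,p_kz^k\Big)\,f\big(p_k+(q^k-1)z^{-k}\big).$$
This is the Schur case of Macdonald's operator; see [16]. Hence, if $E_i$ denotes $E$ acting on the $i$th set of variables, $E_iZ/Z$ does not depend on $i$.

Set $q=e^{\hbar\xi}$. The operator then shifts $a_{ik}$ by $\hbar^2\xi kz^{-k}+O(\hbar^3)$, so
$$E_iZ/Z=[z^0]e^{\xi u_i(z)}+O(\hbar).$$
Extract the coefficient of $\hbar^0\xi^m$. ∎

We now work in $K((h))[[t]]$, where $K=\mathbb C$ or $\mathbb C[\tau]$. An element is *regular* if it lies in $K[[h,t]]$. It is a *coordinate* if its value at $t=0$ lies in $h+h^2K[[h]]$. Substitution of a coordinate is defined by Taylor expansion about its value at $t=0$. Coordinates form a group under composition, and residues of differentials are invariant under them. So if $x(h)$ and $v(z)$ are inverse coordinates, then
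$$k\,[z^k]v=\operatorname{Res}x^{-k}dh\quad(k\in\mathbb Z),\qquad [z^0]v^m=\operatorname{Res}h^m\frac{dx}x .\tag{3}$$

**Proposition 5.** *Take complex weights with $a_{i1}=1$, and let $x_i(h)$ be the inverse of $u_i(z)$. There exist $w\in h+th^{-1}\mathbb C[h^{-1}][[t]]$ and regular units $g_1,g_2,g_3$ such that $x_i=wg_i$ and*
$$w+\bar w\ \text{ is regular},\qquad\text{where }\ \bar w=\frac t{w\,g_1g_2g_3}.\tag{4}$$
*Moreover $M=-[h^{-1}]w$.*

*Proof.* **Construction.** We first find $w$, $g_i$ and $\beta_i\in t\,\mathbb C[z^{-1}][[t]]$ satisfying (4) and
$$a_i(wg_i)+\beta_i(wg_i)=h.$$
At $t=0$ take $w=h$ and $g_i=y_i/h$, where $y_i$ is the compositional inverse of $a_i$. Given all lower orders, (4) determines $[t^n]w$. The other equation then prescribes
$$a_i'(y_i)\,h\,[t^n]g_i+([t^n]\beta_i)(y_i).$$
This can be solved because $\mathbb C((h))=h\mathbb C[[h]]\oplus\mathbb C[y_i^{-1}]$. We must show that $\beta_i=\alpha_i$.

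**A deformation.** Put $\phi=\log g_1$ and consider the coordinates
$$X_1=we^{\tau\phi},\qquad X_2=wg_2e^{(1-\tau)\phi},\qquad X_3=wg_3,$$
with inverses $v_1,v_2,v_3$. Since $X_i/w$ is a regular unit, (3) gives
$$[z^0]v_i^m=\operatorname{Res}h^m\,dw/w .\tag{5}$$
This vanishes for $m=1$, so we can write $v_i=\sum_{k\ge1}(b_{ik}z^k+\beta_{ik}z^{-k})$ with coefficients in $\mathbb C[\tau][[t]]$. Let $U_i$ be the series $u_i$ formed with the weights $b$. We claim that $v_i=U_i$. At $\tau=1$ this says $\beta_i=\alpha_i$, and then (5) with $m=2$ gives $M=-[h^{-1}]w$.

**The claim at $\tau=0$.** Here $X_1=w$, so (3) gives $b_{11}=1$ and $b_{1k}=0$ for $k>1$. With these weights only $\sigma_1=1$ contributes, and $F=\sum_kt^kb_{2k}b_{3k}/k$. Thus $[z^{-k}]U_2=t^kb_{3k}$.

Both $w+\bar w$ and $w\bar w$ are regular. Hence so is
$$(X_2/w)^k(w^k+\bar w^k)=X_2^k+t^kX_3^{-k}.$$
Its residue vanishes, which by (3) means $\beta_{2k}=t^kb_{3k}$. So $v_2=U_2$, and symmetrically $v_3=U_3$.

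By (5) and Lemma 4, $[z^0]v_1^m=[z^0]U_1^m$ for all $m$. For a series $z+\sum_{k\ge1}\beta_kz^{-k}$, the constant term of its $(k+1)$st power is $(k+1)\beta_k$ plus a polynomial in the earlier coefficients. Hence $v_1=U_1$.

**Propagation.** Choose regular $\Phi,\Psi$ with $\partial_h\Psi=\Phi$ and $\partial_h\Phi=\phi$, and let $\eta=(-1,1,0)$. Differentiating $v_i(X_i)=h$ gives $\partial_\tau v_i=\eta_i\,z\partial_z\Phi(v_i)$. Therefore
$$\partial_\tau\big(\beta_{ik}-kF_{ik}(b)\big)=-kL_{ik}(v),\tag{6}$$
where
$$L_{ik}(v)=\eta_i[z^{-k}]\Phi(v_i)+\sum_{j,l}\eta_j\,l\,\frac{\partial F_{ik}}{\partial a_{jl}}(b)\,[z^l]\Phi(v_j).$$
The sum is finite modulo each power of $t$.

By Lemma 4, $\sum_j\eta_j[z^0]\Psi(u_j)=0$ identically in the weights, with $\Psi$ held fixed. This expression converges because $[z^0]u_j^m=O(t^{m/2})$. Differentiating it in $a_{ik}$ and evaluating at $b$ gives $L_{ik}(U)=0$. So if $v\equiv U$ modulo $\tau^m$, with $m\ge1$, then (6) gives $v\equiv U$ modulo $\tau^{m+1}$. The claim follows by induction. ∎

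## 3. Proof of Theorem 1(a)

### 3.1 Reductions

The coefficients of $M$ are polynomials in the parameters. Specializing a parameter $y$ to a value $c$ preserves both algebraicity and D-finiteness: divide the equation by the largest possible power of $y-c$, then set $y=c$.

It suffices to prove algebraicity over $\mathbb C(t)$ when the parameters are algebraically independent complex numbers. Indeed, the existence of an equation of given degrees is a linear problem over the field they generate. For such parameters $a_i$ has degree $d_i$ and $a_{i1}\ne0$.

Replace each $a_i(z)$ by $\mu^{-1}a_i(\mu z/a_{i1})$. Since there are $n+2$ cycles, this only rescales $M$ and $t$. Taking $\mu$ small, we may assume that $a_{i1}=1$ and that $a_i$ is holomorphic on $|z|\le3$, with $|a_i'-1|\le1/100$ there.

### 3.2 An analytic problem with a unique solution

Let $0<\varepsilon\le1/8$. A *solution at* $t\in\mathbb C$ consists of holomorphic functions

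- $w$ on $|h|>\varepsilon/2$, with $|w-h|\le\varepsilon/10$ and $w-h\to0$ at infinity;
- $g_1,g_2,g_3,B$ on $|h|<2$, with $|g_i-1|\le1/10$;
- $\alpha_1,\alpha_2,\alpha_3$ on $|z|>\varepsilon/4$, with $|\alpha_i|\le\varepsilon/10$ and $\alpha_i\to0$ at infinity.

With $x_i=wg_i$ and $u_i=a_i+\alpha_i$, they must satisfy
$$u_i(x_i(h))=h,\qquad w+\frac t{wg_1g_2g_3}=B\qquad(\varepsilon/2<|h|<2).\tag{7}$$
The bounds give $|x_i/h-1|<1/3$, so the composition is defined.

**Lemma 6.** *One can fix $\varepsilon$ so that, for all sufficiently small $t$, there is exactly one solution at $t$. It satisfies $M(t)=\lim_{h\to\infty}h(h-w)$.*

*Proof.* **Existence.** We have $|a_{ik}|\le1$, and the number of rooted planar hypermaps grows only exponentially. Hence $|kF_{ik}|\le(C|t|)^k$ for small $t$. So the series $\alpha_i$ of Section 2 converges on $|z|>\varepsilon/4$ and tends uniformly to 0 with $t$.

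By Rouché's theorem on the disc $|z-h|\le|h|/10$, the function $u_i$ has an inverse $x_i$, holomorphic in $(t,h)$ for small $t$ and $\varepsilon/3<|h|<5/2$. Its expansion in $t$ is the formal inverse.

Split $\log(x_i/h)$ into its negative and nonnegative Laurent parts in $h$. By Proposition 5, their expansions in $t$ are $\log(w/h)$ and $\log g_i$. So $w$ converges on $|h|>\varepsilon/3$, the $g_i$ converge on $|h|<5/2$, and (7) holds. At $t=0$ we have $w=h$ and $|g_i-1|\le1/99$, so the required bounds hold for small $t$. The formula for $M$ comes from Proposition 5.

**Uniqueness.** Denote a second solution by tildes. Let $D$ be the root mean square of $w-\tilde w$ on $|h|=\varepsilon$, and let $G=\max_i\max_{|h|\le1}|g_i-\tilde g_i|$. Below, $C$ denotes absolute constants.

The difference $w-\tilde w$ has only negative powers of $h$. Projecting the second equation of (7) onto these powers gives
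$$D\le C|t|\varepsilon^{-2}(D+G).\tag{8}$$

The change of variable $h=u_i(z)$ gives
$$[z^{-k}]\alpha_i=-\frac1{2\pi \mathrm i\,k}\oint_{|h|=\varepsilon}x_i^k\,dh.$$
On this circle $|x_i|,|\tilde x_i|\le2\varepsilon$, so $|[z^{-k}](\alpha_i-\tilde\alpha_i)|\le C(2\varepsilon)^k(D+G)$. Hence $|\alpha_i-\tilde\alpha_i|\le C\varepsilon(D+G)$ on $|z|\ge1/2$.

Now let $|h|=1$. Both $x_i$ and $\tilde x_i$ lie in the disc $|z-h|\le1/3$, on which $|u_i'-1|\le1/2$. Therefore
$$|x_i-\tilde x_i|\le2|u_i(x_i)-u_i(\tilde x_i)|=2|(\tilde\alpha_i-\alpha_i)(\tilde x_i)|\le C\varepsilon(D+G).$$
Also $|w-\tilde w|\le2\varepsilon D$ on $|h|=1$, by Cauchy–Schwarz. Since $g_i=x_i/w$, the maximum principle gives
$$G\le C\varepsilon(D+G).\tag{9}$$
Choose $\varepsilon$ small, and then $t$ small. Inequalities (8) and (9) force $D=G=0$, and (7) then determines $\alpha_i$ and $B$. ∎

### 3.3 The Weyl group

**Lemma 7.** *Suppose $\sum1/d_i>1$. For each small $t\ne0$, all functions in the solution at $t$ are algebraic functions of their argument.*

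*Proof.* **The sheets.** On $\{|z|>\varepsilon/4\}\cup\{\infty\}$, the function $u_i$ is meromorphic with $d_i$ poles counted with multiplicity, all outside $|z|\le3$. We have $|u_i|<\varepsilon$ on $|z|=\varepsilon/2$, and $|u_i-z|<1/2$ on $|z|=2$. By the argument principle on the Riemann sphere, the equation $u_i(z)=h$ has

- $d_i$ solutions in $|z|>\varepsilon/2$ when $\varepsilon<|h|\le\infty$;
- $d_i-1$ solutions in $|z|>2$ when $|h|<1$.

In each case the solutions form the fibre of a proper holomorphic map. So symmetric Laurent polynomials in them are meromorphic in $h$ on the region indicated.

For $\varepsilon<|h|<1$, the first list consists of $x_{i1}:=x_i(h)$ together with the second list $x_{i2},\dots,x_{id_i}$. Choose holomorphic branches of all of these on a small disc in this annulus.

**The group.** Let $\Lambda$ be the lattice with orthogonal basis $e_0$ and $e_{ij}$ $(1\le i\le3,\ 1\le j\le d_i)$, where $\langle e_0,e_0\rangle=-1$ and $\langle e_{ij},e_{ij}\rangle=1$. The vectors
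$$\delta=e_0-e_{11}-e_{21}-e_{31},\qquad e_{ij}-e_{i,j+1}$$
have square 2. Let $\mathcal W$ be the group generated by the reflections in them.

The differences $e_{ij}-e_{i,j+1}$ span a positive definite space. The component of $\delta$ orthogonal to that space is $e_0-\sum_{i,j}e_{ij}/d_i$, whose square is $\sum1/d_i-1>0$. So all these vectors span a positive definite lattice. The group $\mathcal W$ preserves this lattice and fixes its orthogonal complement pointwise. Hence $\mathcal W$ is finite. It is a Weyl group of type A, D or E.

**Orbit sums.** For $\lambda=me_0+\sum n_{ij}e_{ij}\in\Lambda$ and a $\mathcal W$-orbit $O\subset\Lambda$, put
$$x^\lambda=(tw)^m\prod_{i,j}x_{ij}^{n_{ij}},\qquad \chi_O=\sum_{\lambda\in O}x^\lambda .$$
The sum $\chi_O$ is symmetric in each list $x_{i1},\dots,x_{id_i}$. So it extends meromorphically to $\varepsilon<|h|\le\infty$.

Next let $\ell=-\langle\lambda,\delta\rangle=m+\sum_in_{i1}$. Then
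$$x^\lambda=w^\ell A_\lambda,\qquad A_\lambda=t^m\prod_ig_i^{n_{i1}}\prod_{i,\ j\ge2}x_{ij}^{n_{ij}} .$$
The reflection in $\delta$ sends $\lambda$ to $\lambda+\ell\delta$, and $x^\delta=\bar w/w$. Hence
$$2\chi_O=\sum_{\lambda\in O}(w^\ell+\bar w^\ell)A_\lambda .$$
On $|h|<1$, the function $w+\bar w=B$ is holomorphic, and $w\bar w=t/(g_1g_2g_3)$ is holomorphic and nowhere zero. So $w^\ell+\bar w^\ell$ is holomorphic there for every $\ell\in\mathbb Z$. The last sum is thus a Laurent polynomial with holomorphic coefficients, symmetric in each list $x_{i2},\dots,x_{id_i}$. It follows that $\chi_O$ is also meromorphic on $|h|<1$.

Therefore $\chi_O$ is rational. Applying this to the orbits $kO$ shows that all power sums of the finite family $(x^\lambda)_{\lambda\in O}$ are rational. So every $x^\lambda$ is algebraic. In particular $w$ and the $x_i$ are algebraic, and hence so are $g_i$, $B$ and $\alpha_i$. ∎

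### 3.4 Algebraicity in $t$

Identify $\mathbb C$ with $\mathbb R^2$. A holomorphic algebraic function on a semialgebraic domain has a semialgebraic graph [2, §8.1].

Fix a small punctured disc of values of $t$. Let $T_N$ be the set of those $t$ for which each function in the solution has a graph described by sign conditions on at most $N$ real polynomials of degree at most $N$. By Lemma 7, the sets $T_N$ cover the punctured disc.

For fixed $N$, such descriptions form finitely many families, parametrized by real coefficients. The assertion that they describe a solution at $t$ with $\lim h(h-w)=m$ is a first-order statement over $\mathbb R$, since holomorphy and limits have first-order definitions. By the Tarski–Seidenberg theorem and the uniqueness in Lemma 6, the set
$$\{(t,M(t)):t\in T_N\}$$
is semialgebraic.

A semialgebraic set with empty interior has measure zero, so some $T_N$ contains a disc. On a horizontal segment in that disc, the real and imaginary parts of $M$ are semialgebraic, hence algebraic. So $M$ satisfies a nonzero polynomial equation over $\mathbb C[t]$ on the segment. By analytic continuation it satisfies the equation identically. This proves Theorem 1(a). ∎

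## 4. Sharpness

The obstruction comes from flat tilings, which are known to produce modular forms [10].

*Proof of Theorem 1(b).* After reordering, $(d_1,d_2,d_3)$ is coordinatewise at least one of
$$(m_1,m_2,m_3)=(3,3,3),\quad(2,4,4),\quad(2,3,6).$$
Suppose that $M$ is D-finite. This property survives differentiation in a parameter: if $LM=0$, then $L(\partial M)=-(\partial L)M$ is D-finite. Specialize to $Q_i=1$ and differentiate in $a_{31}$. Then set $a_{ik}=1$ if $k\mid m_i$, and $a_{ik}=0$ otherwise. We find that the resulting series $F_{31}$ is D-finite.

Rooted hypermaps with $\sigma_i^{m_i}=1$ correspond, through the stabilizer of the root, to subgroups of finite index in the Euclidean triangle group. This group is $\mathcal O\rtimes\langle\zeta\rangle$ acting on $\mathbb C$, where $\zeta=e^{2\pi \mathrm i/m_3}$, $\mathcal O=\mathbb Z[\zeta]$, and the third generator is the rotation $\zeta$.

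The root is fixed by $\sigma_3$ exactly when the subgroup contains $\zeta$. This means that it equals $I\rtimes\langle\zeta\rangle$ for a nonzero ideal $I$. Its index is the norm $\mathrm N(I)$. Since $I$ is principal, the quotient surface is a sphere. Hence
$$F_{31}=\theta(t):=\sum_{I\ne0}t^{\mathrm N(I)} .$$

This series has integer coefficients and radius of convergence 1. If it were D-finite, it would be rational by the Pólya–Carlson theorem. By the Skolem–Mahler–Lech theorem, its infinite support would then contain an infinite arithmetic progression. Choose a prime that is inert in $\mathcal O$ and does not divide the common difference. Some term of the progression is divisible exactly once by that prime, so it is not a norm. This is a contradiction. ∎

*Proof of Corollary 2.* The first assertion is Theorem 1(a) with $d_1=2$.

For the second, consider triangulations with degrees in $\{2,6\}$, a set of order 6, rooted at a vertex of degree 2. In the group of type $(2,3,6)$, they correspond to the subgroups that contain $\zeta^2$ but contain no half-turn and no rotation of order 3 centred outside $\mathcal O$. These are the groups $(1-\zeta^2)I\rtimes\langle\zeta^2\rangle$, of index $6\mathrm N(I)$, and their quotients are spheres. By Euler's formula each such triangulation has exactly three vertices of degree 2. So $F=\theta(t^6)/6$, and $M$ is not D-finite. ∎

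## 5. Proof of Theorem 3

A triangulation is non-separable exactly when it is loopless. We use inclusion–exclusion. In a loopless triangulation $T$, mark any set of vertices of degree at most 4. Give weight $-t$ to marked vertices and weight $t$ to the others. Summing over markings leaves exactly the triangulations with all degrees at least 5.

We weight unrooted objects by $1/|\mathrm{Aut}|$, where automorphisms preserve orientation. A triangulation with $3n$ edges has $n+2$ vertices and $6n$ darts. So the operator $\Theta f=6t\,(t^{-2}f)'$ converts this count into the rooted series.

### 5.1 Clusters

A *cluster* is a connected component of the subgraph induced by the marked vertices. A face is *full* if its three vertices are marked. Two consecutive edges at a marked vertex both belong to its cluster exactly when the face between them is full.

Suppose first that a cluster has no full face. Each of its vertices then has at most two cluster edges. If it has two, it has degree 4 and these edges are opposite. So the cluster is a single vertex, a path whose inner vertices have degree 4, or a cycle. In the last case $T$ is a bipyramid with this cycle as its equator.

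Suppose next that it has a full face. At a vertex of a full face the cluster edges are consecutive, because the degree is at most 4. Each of them therefore borders a full face. By connectivity, every vertex of the cluster is of one of three kinds:

- a *tip*, with one full face and degree 3 or 4;
- a *side*, with two full faces and degree 4;
- an *interior* vertex, all of whose faces are full.

Let $x$ be a tip with full face $xyz$. If the other face at $yz$ is not full, the cluster is a triangle with three tips. If it is full, then $y$ and $z$ are sides, and the cluster is a rhombus with two tips. If there is no tip, then either all of $T$ is marked, or the sides form the equator of a bipyramid with one marked apex.

Consider a cluster that is a vertex, path, triangle or rhombus. The open stars of its vertices together form an open disc. The boundary length $k$ of this disc is the number of its triangles with exactly one marked vertex. Thus $k$ is

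- the degree, for a single vertex;
- the sum of $\deg-2$ over the two ends, for a path;
- the sum of $\deg-3$ over the tips, for a triangle or rhombus.

If $k=0$, the disc and one unmarked vertex make up the whole sphere. The case $k=1$ would create a loop.

Let $N$ be the subgraph induced by the unmarked vertices, and suppose it has an edge. Its faces are then these discs and the unmarked triangles. So $N$ is a connected loopless map with faces of degrees 2, 3 and 4. Conversely, the faces of any such map can be filled independently, and no filling creates a loop.

The total weight of the fillings of a $k$-gon is $k$ times the coefficient of $X^k$ in
$$\frac{X^3}3-t\sum_{j=2}^4\frac{X^j}j+\frac{t^2(1+X+X^2)^2}{2(1+t)}-\frac{t^3(1+X)^3}3+\frac{t^4(1+X)^2}2 .$$
The five terms correspond to the empty triangle, the vertex, the path, the triangle and the rhombus. For $k=2,3,4$ this weight is $\gamma_k$.

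### 5.2 Loopless and simple maps

For now let $\gamma_1,\dots,\gamma_4$ be indeterminates. Let $W_k$ count rooted planar maps with root face of degree $k$, with weight $t$ per vertex and $\gamma_j$ per other face of degree $j\le4$.

We use the classical one-cut formula; see [6] and [11, Chapter 3]. Put $x=z+S+R/z$ and $P(x)=\sum_j\gamma_jx^{j-1}$, where $S=[z^0]P(x)$ and $R=t+[z^{-1}]P(x)$. Then
$$W_k=[z^0]\;x^k\,(z-R/z)\,\big(x-P(x)\big)_{<0},\tag{10}$$
where the subscript keeps the negative powers of $z$. In our case
$$\big(x-P(x)\big)_{<0}=\frac tz-\frac{(\gamma_3+3\gamma_4S)R^2}{z^2}-\frac{\gamma_4R^3}{z^3}.$$

We remove short cycles by substitution, as in [7]. Group maps according to what remains after emptying their outermost loops, as seen from the root face. Each such loop contributes a factor $W_1/t=\gamma_1+\cdots$. Choose the series $\gamma_1$ so that $W_1=0$. Then $W_k$ counts loopless maps.

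Put $R=tr$ and $S=ts$. The equation $W_1=0$ becomes (1), and the equation for $R$ becomes (2). Expanding (10) gives
$$t^{-2}W_2=Y_2+1,\qquad t^{-2}W_3=Y_3+t,\qquad t^{-2}W_4=Y_4+2t+2t^2 .\tag{11}$$

Likewise, collapsing the outermost 2-cycles of a loopless map gives a simple map, each of whose edges contributes $W_2/t^2=1+\gamma_2+\cdots$. Choose $\gamma_2$ so that $W_2=t^2$. Then (11) counts simple maps, with (2) replaced by $Y_2=0$.

In both cases $r$ and $s$ lie in $\mathbb Q[\gamma_3,\gamma_4][[t,\gamma_2]]$. We may therefore substitute the series $\gamma_k(t)$.

### 5.3 Summation

In case (a), the configurations in which $N$ has an edge contribute
$$\mathcal F=\sum_N\frac{t^{v}\prod_k\gamma_k^{f_k}}{|\mathrm{Aut}\,N|},$$
where $N$ has $v$ vertices and $f_k$ faces of degree $k$. Euler's formula reads $v-2=\sum_k(k/2-1)f_k$, and $\partial\mathcal F/\partial\gamma_k=W_k/k$. Hence
$$\Theta\mathcal F=t^{-2}(c_2W_2+c_3W_3+c_4W_4).\tag{12}$$

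In case (b), $N$ must be simple. Unless $N$ is a path with one or two edges, its faces are bounded by 3-cycles and 4-cycles. The nonempty fillings of such faces are a single vertex, a path with end degrees $(3,4)$ or $(4,4)$, and a triangle with three tips of degree 4. None of these creates a multiple edge. Leaving out the two paths, we get
$$\Theta\mathcal F=t^{-2}\big(c_3W_3+c_4(W_4-2t^3)\big).\tag{13}$$

The remaining configurations are listed in the table below. For the first row, note that a loopless triangulation of maximum degree at most 4 has at most six vertices, and that a double edge forces the degree sequence $2244$. The five possibilities are therefore $222$, $2244$, $3333$, $33444$ and $444444$, with $6,4,12,6,24$ automorphisms respectively.

| Configuration | Case (a) | Case (b) |
|---|---|---|
| all vertices marked | $-\frac{t^3}6+\frac{t^4}3-\frac{t^5}6+\frac{t^6}{24}$ | $-\frac{t^3}6+\frac{t^4}{12}-\frac{t^5}6+\frac{t^6}{24}$ |
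| marked equator | $\sum_{m\ge2}\frac{(-t)^{m+2}}{2m}$ | $\sum_{m\ge3}\frac{(-t)^{m+2}}{2m}$ |
| marked equator and one apex | $-\frac{t^4}2+\frac{t^5}3-\frac{t^6}4$ | $\frac{t^5}3-\frac{t^6}4$ |
| cluster with $k=0$ | $\frac{t^3}{2(1+t)}-\frac{t^4}3+\frac{t^5}2$ | $\frac{t^3}2-\frac{t^4}3+\frac{t^5}2$ |
| $N$ is one edge | included in (12) | $-\frac{t^3}2+\frac{t^4}{2(1+t)}-t^5+\frac{t^6}2$ |
| $N$ is a two-edge path | included in (12) | $\frac{t^5}{2(1+t)}$ |

The last column uses two facts. A simple triangulation other than the triangle has no vertex of degree 2. Also, the only simple fillings of the two-edge path are marked paths whose two ends are adjacent to its middle vertex.

Applying $\Theta$ to the column sums gives, in case (a),
$$-t-6t^2+12t^3-5t^4+\frac{3t}{(1+t)^2}+\frac{3t^2}{1+t}=-c_2-tc_3-(2t+2t^2)c_4,$$
and in case (b),
$$-t-6t^3+7t^4+\frac{3t^2}{1+t}=-tc_3-2t^2c_4 .$$
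Adding these to (12) and (13) and using (11) proves (a) and (b).

### 5.4 Asymptotics

Let $\mathbb K=\sum k_nt^n$ be Bernardi's series, in which the ends of the root edge are exempt. We use three results from [1, Section 7]:

- $\rho$ is the only singularity of $\mathbb K$ on its circle of convergence;
- $k_n\sim\lambda_Kn^{-5/2}\rho^{-n}$ with $\lambda_K>0$;
- $k_{n-9}\le k_n^*\le k_n$.

Apply the inclusion–exclusion without marking the ends of the root edge, and open that edge into a digon. This gives $\mathbb K=t^{-2}W_2-1=Y_2$.

We claim that $r,s\in\mathbb Q(t,\mathbb K)$. Let $(\tilde r,\tilde s)$ be a conjugate pair over this field, written as Puiseux series in $t$. It satisfies (1) and (2), and
$$\tilde r-t\gamma_4\tilde r^3-t\tilde s^2=1+\mathbb K.\tag{14}$$
Put $\nu=-\operatorname{val}\tilde r$. Note that $t\gamma_4\sim-t^2$ and $\tilde s=\gamma_3\tilde r^2/(1-3t\gamma_4\tilde r^2)$.

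- If $0<\nu<1$, then $\operatorname{val}\tilde s=-2\nu$, and (2) forces $\nu=1/2$. The pole of $t\tilde s^2$ in (14) then cannot cancel.
- If $\nu=1$, then $\operatorname{val}\tilde s\le-2$, and again this pole cannot cancel.
- If $\nu>1$, then $\tilde s\sim1/(3t^2)$, and (14) forces $\nu=5/3$. The right side of (2) is then asymptotic to $-1/(3t)$, while the left side tends to 0.

Hence $\tilde r$ and $\tilde s$ have nonnegative valuation. Equation (1) now gives $\operatorname{val}(\tilde s-s)\ge\operatorname{val}(\tilde r-r)$. Equation (2) then gives $\operatorname{val}(\tilde r-r)\ge1+\operatorname{val}(\tilde r-r)$. So $(\tilde r,\tilde s)=(r,s)$, which proves the claim.

By (a), the series $\sum k_n^*t^n$ is therefore a rational function of $t$ and $\mathbb K$. It is bounded on $|t|<\rho$ because $0\le k_n^*\le k_n$. So it has no singularity on $|t|=\rho$ other than $\rho$. Singularity analysis of algebraic functions gives $k_n^*\sim\lambda n^{\beta}\rho^{-n}$ for some $\lambda>0$ and $\beta\in\mathbb Q$. The inequalities $k_{n-9}\le k_n^*\le k_n$ force $\beta=-5/2$. This proves (c). ∎
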